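\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\cp}{\mathbb{CP}}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cW}{\mathcal W}
\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{remark}{Remark}

\begin{document}

\title[The Severi problem for a tame almost complex structure]
{The Severi problem and symplectic isotopy\\ for an arbitrary tame
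almost complex structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The symplectic isotopy problem in $\cp^2$ is studied with the almost complex
structure held fixed. It is shown that for every tame $J$, generic or not, the
irreducible nodal $J$-holomorphic curves of any given degree and any possible
genus form a non-empty connected manifold. Consequently a symplectic isotopy can
be made to follow any prescribed path of tame structures. The proof combines a
form of automatic transversality which is uniform near singular curves with a
Morse theory on the space of cycles.
\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

The subject of this paper is the following question.

\smallskip
{\it Let $J$ be an almost complex structure on $\cp^2$ tamed by the
Fubini--Study form, and let $C_0,C_1$ be irreducible nodal $J$-holomorphic curves
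of the same degree and genus. Is there an isotopy from $C_0$ to $C_1$ through
nodal curves which are all holomorphic for this same $J$?}
\smallskip

A curve is {\sl nodal} if its singularities, if any, are transversal double
points. For the standard complex structure the question is the Severi problem,
solved by Harris \cite{Ha}. If $J$ may vary during the isotopy, it becomes the
{\sl symplectic isotopy problem}. For embedded surfaces the latter was solved in
degree $d\le2$ by Gromov \cite{Gro}, for $d=3$ by Sikorav \cite{Sk}, for $d\le6$
by Shevchishin \cite[Theorem~1]{Sh1}, and for $d\le17$ by Siebert and Tian
\cite{ST}. Nodal surfaces were treated by Barraud \cite{Ba} in genus $0$ and by
Shevchishin \cite{Sh2} in genus at most $4$. Recently Li, Li and Sun \cite{LLS}
settled all degrees and genera; they report that the embedded case is also proved
in a preprint of Gu.

Beyond the lowest degrees, the proofs in the papers just cited perturb or rebuild
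the almost complex structure. Much less is known when it is fixed. Sikorav
\cite[\S7]{Sk} raised the question whether the embedded $J$-curves in a given
class have even finitely many components. Zhang \cite{Zh} studied sphere classes
and plane cubics for arbitrary tame $J$. Our main result answers the above
question completely.

\begin{main}\label{main1}
Let $J$ be any smooth tame almost complex structure on $\cp^2$. For all $d\ge1$
and $0\le g\le(d-1)(d-2)/2$, the irreducible nodal $J$-curves of degree $d$ and
genus $g$ form a non-empty connected manifold of real dimension $2(3d+g-1)$.

More generally, two nodal $J$-curves are isotopic through nodal $J$-curves if and
only if their components can be matched preserving degree and genus.
\end{main}

This contains the symplectic isotopy theorem in all degrees and genera, in the
following stronger form.

\begin{main}\label{main2}
Let $J_t$, $t\in[0,1]$, be any smooth path of tame structures, and let $C_0$,
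$C_1$ be irreducible nodal curves of the same degree and genus, holomorphic for
$J_0$ and $J_1$ respectively. Then they are the ends of a smooth isotopy of nodal
curves $C_t$ in which $C_t$ is $J_t$-holomorphic for every $t$.
\end{main}

Special choices of the path give isotopies relative to a curve with arbitrary
singularities, and isotopies along which the K\"ahler angle is controlled; see
Paragraph~\ref{p:appl}. The method also applies to loops. Let $\cJ$ be the space
of tame structures, $\cW(J)$ the space of irreducible {\sl immersed} $J$-curves of
degree $d$ and genus $g$, and $\cW$ the space of pairs $(C,J)$ with $C\in\cW(J)$.

\begin{main}\label{main3}
For every $J\in\cJ$ the map $\pi_1(\cW(J))\to\pi_1(\cW)$ is surjective. In
particular, every symplectic isotopy between two embedded $J$-curves is
homotopic, with fixed ends, to an isotopy through $J$-curves.
\end{main}

\subsection{Overview of the proof}
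Join $J$ to the standard structure by a path $J_t$, and let $\cV$ be the space of
immersed $J_t$-curves of given degree and Euler characteristic. By automatic
transversality \cite{Gro,HLS} the function $t$ has no critical points on $\cV$.
It is not proper, however, so components of its fibers could appear or merge at
the frontier of $\cV$ in the space of cycles. We show that they do not, and then
apply the theorem of Harris. No earlier isotopy theorem and no gluing theorem is
used.

Shevchishin \cite{Sh1} excludes local extrema of $t$ by a second variation
formula, which requires a generic path. We work instead with {\sl limits of
conormal vectors}. A conormal vector at a curve is represented by a section of
the canonical bundle along it. In Section~\ref{s:est} these sections are
estimated with constants independent of the curve. In Section~\ref{s:sing} we
deduce that the frontier has codimension at least two in a first order sense, and
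at least four except at curves with only nodes and at most one ordinary cusp.

Section~\ref{s:morse} turns this into Morse theory. If the set of bad points were
non-empty, we could find a function $\rho$ vanishing on a piece of it whose
differential is independent of that of the Morse function. A barrier built from
$\rho$ then lets us pass the bad set. Multiple components are passed with another
barrier, which keeps apart the $d$ intersection points with a line.

Limits of conormals and Lemma~\ref{l:sweep} are borrowed from the microlocal
theory of sheaves, and the use of functions vanishing on the bad set was suggested
by the involutivity of micro-supports \cite{KS}. Lemma~\ref{l:level} is a variant
of De Giorgi's level set method. Excluding multiple components by point
conditions goes back to \cite{Sh1,ST}.

\section{Cycles and deformations of pseudoholomorphic curves}

\subsection{The space of cycles}
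Put $X=\cp^2$ and normalize the Fubini--Study form $\omega$ so that a line has
area $1$. In Sections 1--4 we fix $d$ and a smooth family $J_t\in\cJ$, $t\in\rr$,
which is constant for $t\le0$ and for $t\ge1$. Lengths and norms on a $J_t$-curve
refer to the metric induced by the symmetrization of $\omega(\cdot,J_t\cdot)$,
whose area form is $\omega$. The letter $A$ denotes constants independent of $t$
and of the curve.

Let $\cZ$ be the space of pairs $(t,C)$, where $C$ is an effective
$J_t$-holomorphic cycle of degree $d$, with the weak topology of currents. We
write $C$ for the pair. By a {\sl curve} we mean a reduced cycle. Its
normalization is denoted by $u:\Sigma\to X$, where $\Sigma$ may be disconnected,
and $\chi(C)=\chi(\Sigma)$. Points of $\Sigma$ over singular points of $C$ are
called {\sl special}, and $\zeta$ is a holomorphic coordinate centered at the
point under discussion. We recall the standard facts; see \cite{Gro}, \cite{MW}
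and \cite[\S\S1.2, 5.1, 5.2]{Sh1}.

\smallskip
(C1) The space $\cZ$ is metrizable and $t:\cZ\to\rr$ is proper. If $C_n\to Z$, the
supports converge in the Hausdorff sense. Near a smooth point of multiplicity one
of $Z$, the $C_n$ are graphs converging in $C^\infty$. In particular curves form
an open subset of $\cZ$. The area of a cycle in a ball of radius $r$ is at most
$Ar^2$.

(C2) A curve is locally carried to a holomorphic curve by a $C^1$-diffeomorphism.
Local intersection numbers are positive, and every singular point has a positive
nodal number $\delta$. Take coordinates $(z,w)$ centered at a point, in which
$J_t$ is standard at that point. For a branch of multiplicity $m$, the Taylor
polynomial of $u$ of degree $2m-1$ is holomorphic. Two distinct smooth branches,
written as graphs, differ by $cz^k+O(|z|^{k+1})$ with $c\ne0$. A branch of
multiplicity two can be written as
\begin{equation}\label{e:cusp}
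u(\zeta)=\bigl(\zeta^2+O(|\zeta|^3),\ c_3\zeta^3+O(|\zeta|^4)\bigr).
\end{equation}
It is an {\sl ordinary cusp} if $c_3\ne0$, and then $\delta=1$. Irreducible curves
of degree at most two are embedded.

(C3) Let $C_n\to Z$ be curves and $B$ a small ball about $q\in Z$. For large $n$
the surface $u_n^{-1}(B)$ has no closed component, and has one boundary circle for
each branch of $Z$ at $q$. Two branches are {\sl joined} in $C_n$ if their circles
lie on one component. If a component $G$ carries $k$ branches whose union has
nodal number $\delta_0$, then
\begin{equation}\label{e:genus}
\chi(G)-2\delta(u_n|_G)=k-2\delta_0 .
\end{equation}
We have $\chi(C_n)\le\chi(Z)$, with equality exactly when all such $G$ are discs.
In that case $u_n\to u$ in $C^\infty$ after reparameterization.

(C4) There is a unique $J$-line tangent to a given complex direction at a given
point. Lines are embedded and form a compact manifold, which varies smoothly
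with~$J$.
\smallskip

Formula \eqref{e:genus} has three consequences which we shall use. A smooth branch
joined to no other is approximated by an embedded disc. If the branches of a node
are joined, $G$ is an embedded annulus. At an ordinary cusp, $G$ is embedded or is
a disc.

\subsection{The normal operator and the strata}
Let $R$ be the zero divisor of $du$ and $N=u^*TX/T\Sigma(R)$ the normal bundle.
The linearized Cauchy--Riemann operator induces an operator $D$ on $N$, the sum of
$\dbar$ and an antilinear term of order zero; see \cite{IS} and
\cite[\S1.5]{Sh1}. Let $j$ be the complex structure of $\Sigma$. If
$(\tau,\dot\jmath,v)$ is a first order deformation of $(t,j,u)$, the normal part
$\xi=v^N$ satisfies
\begin{equation}\label{e:lin}
D\xi=\tau\gamma,\qquad \gamma=-\tfrac12(\dot J_t\circ du\circ j)^N .
\end{equation}
For a divisor $F=\sum n_pp$ on $\Sigma$, let $V(F)$ be the real vector space of
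solutions of $D\xi=0$ off $\supp F$ with $\xi=O(|\zeta|^{-n_p})$ at every $p$.

\begin{lem}\label{l:RR}
Let $\Sigma'$ be a component of $\Sigma$ of degree $d'$, and let $\deg$ denote the
degree on $\Sigma'$.

{\rm i)} If $\deg(R-F)<3d'$, then $D$ is surjective on $N(F)|_{\Sigma'}$.

{\rm ii)} If $p\in\Sigma'$ and $\deg(R-F+p)<3d'$, then $\dim V(F)/V(F-p)=2$.

{\rm iii)} If $\deg(F-R)\le2$, an element of $V(F)$ with more than $d^2+2$ zeros in
$\Sigma'\setminus\supp F$ vanishes on $\Sigma'$.
\end{lem}

\begin{proof}
Multiplying a frame by $\zeta^k$ changes the antilinear term by a factor of
modulus one. So $D$ induces on $N(F)$ an operator of the same kind, with bounded
coefficients and with kernel $V(F)$. If $\Sigma'$ has genus $g'$, then
$\deg N(F)=2g'-2+3d'-\deg(R-F)$. By \cite{HLS}, such an operator is surjective in
degree greater than $2g'-2$, and its solutions have only positive zeros. It remains
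to use the Riemann--Roch formula and the inequality $2g'+3d'\le d^2+2$.
\end{proof}

\begin{defi}
Fix an integer $\chi_0$, and let $\cV\subset\cZ$ consist of the immersed curves
($R=0$) with $\chi(C)=\chi_0$. Its fiber over $t$ is $\cV_t$. A curve is {\sl
elementary} if its singular points are nodes and at most one ordinary cusp. The
elementary curves with given numbers of nodes and cusps form an {\sl elementary
stratum}. A {\sl stratum} is either an elementary stratum or $\cV$.
\end{defi}

\begin{lem}\label{l:strata}
{\rm i)} Every stratum is a manifold. Its tangent space is the space of smooth
solutions $(\tau,\xi)$ of \eqref{e:lin}, and $t$ is a submersion on it.

{\rm ii)} The curves which are not nodal form a closed subset of codimension at
least two in $\cV$ and in each $\cV_t$. Let $\Gamma$ be a reduced curve of any
degree, holomorphic for the values of $t$ considered. Then the same holds for the
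curves which fail to meet $\Gamma$ transversally at smooth points of both.
\end{lem}

Here codimension at least two means that the set is covered by countably many
smooth images of manifolds whose dimension is smaller by two. Such a set is nowhere
dense and separates no connected open set.

\begin{proof}
i) The operator $D$ is surjective. Hence the holomorphic maps near $u$, modulo
reparameterization, form a manifold \cite[\S\S2.2, 2.3]{Sh1}. If $R=0$ this is the
claim. If there is a cusp, the tangent space of this manifold has an additional
plane of vectors with $\xi=0$, which near the cusp have the form
$v=du\bigl((a\zeta^{-1}+O(1))\partial_\zeta\bigr)$. In the equation
$\partial_\zeta u(\zeta_0)=0$ for a nearby cusp, the first component determines
$\zeta_0$. By \eqref{e:cusp}, the second component has derivative $3c_3a$ along
$v$. So the stratum is a submanifold complementary to the additional plane. By (C3)
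its topology is the one induced from $\cZ$.

ii) A component of degree at most two passes only once through a point. Thus by
Lemma~\ref{l:RR} the value and the $\partial$-derivative of $\xi\in V(0)$ can be
prescribed at up to three points with a common image. Consider the conditions for
a tangency of two branches, a triple point, a tangency with $\Gamma$, a double
point on $\Gamma$, and passage through a singular point of $\Gamma$. It follows
that each is a transversal system of equations on the curve and on the points of
$\Sigma$ involved. Each has one more complex equation than it has points.
\end{proof}

\section{A priori estimates for conormal vectors}\label{s:est}

\subsection{Estimates independent of the curve}
For a function $h$ on a part of $\Sigma$, let $l(s)$ be the length of $\{h=s\}$.

\begin{lem}\label{l:level}
For every $A_0$ there is $c>0$ with the following property. Let $C$ be a curve and
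$G\subset\Sigma$ an open set. Let $h:G\to(-s_0,s_0)$ be a continuous proper
function, smooth off a finite set, which takes the value $0$. Assume that
$\int_{h=s}|dh|\le A_0\,l(s)$ for almost all $s$. Then
$\area G\ge\min(cs_0^2,\frac12)$.

If also $\area\{|h|<s\}\le A_0\,l(-s)$ for almost all $s>0$, then
$\area G\ge cs_0^2$.
\end{lem}

\begin{proof}
Put $a(s)=\area\{|h|<s\}>0$ and $l=l(s)+l(-s)$. The coarea formula and the
Cauchy--Schwarz inequality give $l^2\le A_0\,l\,a'$, so $a'\ge l/A_0$ almost
everywhere. A loop of length $\lambda$ in $X$ bounds a disc of area at most
$A\lambda^2$. Capping the boundary of $\{|h|<s\}$ with such discs, we see that
$a(s)$ is within $Al^2$ of an integer. Hence $a\le Al^2$ whenever $a\le\frac12$.
Under the additional assumption this also holds for $a>\frac12$, since then
$a\le2a^2$. In either case $(\sqrt a)'$ is bounded below, and we integrate.
\end{proof}

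The hypothesis will be checked as follows. Let $\mu$ be a non-vanishing section of
a line bundle with a unitary connection, and suppose that
$|\nabla^{0,1}\mu|\le A|\mu|$. Write $\nabla\mu=(dh+i\vartheta)\mu$ with
$h=\log|\mu|$. Then $|\vartheta-{*dh}|\le A$. Orienting a compact regular level
$\{h=s\}$ as the boundary of $\{h<s\}$, we get
\begin{equation}\label{e:flux}
\int_{h=s}|dh|\le A\,l(s)+\int_{h=s}\vartheta .
\end{equation}

Let $K_X$ be the bundle of $(2,0)$-forms of $J_t$. Identify it with
$\mathcal O(-3)$, smoothly in $t$, and use the standard connections on the bundles
$\mathcal O(k)$.

\begin{prop}\label{p:global}
Let $C$ be a curve with $\deg R\le1$, let $q=u(R)$, and let $L$ be a $J_t$-line not
contained in $C$. Let $\eta$ be a section of $u^*K_X$ which is smooth except on $R$
and $u^{-1}(L)$, where it is $O(|\zeta|^{-1})$. If
$|\nabla^{0,1}\eta|\le A_0|\eta|+M$, then
\[
|\eta|\le \frac{A\,M}{\dist(u,L)\,\dist(u,q)},
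\]
where $A$ depends only on $A_0$, $d$ and the family $J_t$. The factor $\dist(u,L)$
may be omitted if no singularities are allowed on $u^{-1}(L)\setminus R$, and
$\dist(u,q)$ is omitted if $R=0$.
\end{prop}

\begin{proof}
For every $J_t$-line $L$ choose a smooth section $s_L$ of $\mathcal O(1)$ with
zero set $L$, whose derivative along $L$ is a complex linear isomorphism on the
normal bundle. Then $|s_L|$ is comparable with $\dist(\cdot,L)$, and
$|\nabla^{0,1}s_L|\le A|s_L|$. By (C4) the constants can be taken independent of
$L$ and $t$.

Let $L'$ be a line through $q$ and put $\mu=\eta\,s_Ls_{L'}$, leaving out the
factors which are not needed. This is a bounded section of $u^*\mathcal O(-k)$
with $k\ge1$, and $|\nabla^{0,1}\mu|\le A(|\mu|+M)$. In particular $\mu$ is
continuous. We may assume $M>0$. On $\{|\mu|>M\}$ we can use \eqref{e:flux}, and
$d\vartheta=2\pi k\,\omega$. So for almost all $s>\log M$,
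\[
\int_{h=s}|dh|+2\pi k\area\{h>s\}\le A\,l(s).
\]
If $\max h=\log M+2s_0$ with $s_0>0$, this shows that $h$ takes all values between
$\log M$ and $\max h$. Both assumptions of Lemma~\ref{l:level} hold for
$h-\log M-s_0$, so $cs_0^2\le d$. Thus $|\mu|\le AM$.

Finally, apply this to two lines $L'$ with orthogonal tangents at $q$. The larger
of the distances to these lines is comparable with the distance to $q$.
\end{proof}

We say that $\phi$ has a pole of order $k$ if $\zeta^k\phi$ has a non-zero limit.

\begin{lem}\label{l:local}
Let $C_n\to Z$ be curves and $B$ a small ball about $q\in Z$. Let $\phi_n$ be
functions on $u_n^{-1}(B)$ with $|\dbar\phi_n|\le A(|\phi_n|+1)$. Assume that
$\phi_n$ is smooth except at one point at most, whose image tends to $q$, and that
there it is continuous or has a simple pole. Assume also that $\phi_n\to\phi$
smoothly away from $q$, and that $|\phi|\le A/\dist(u,q)$.

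{\rm i)} At each point over $q$, the function $\phi$ is continuous or has a pole.
The sum of the orders of these poles is at most one.

{\rm ii)} If the $\phi_n$ are uniformly bounded and the branches at $p_1,p_2$ are
joined in every $C_n$, then $\phi(p_1)=\phi(p_2)$.
\end{lem}

\begin{proof}
On a branch we have $\dbar\phi=a\phi+b$ with bounded $a,b$. Hence
$\phi=e^{f_0}(f_1+f_2)$ with $f_0,f_1$ continuous and $f_2$ meromorphic. This
proves the first assertion. Let $G_n$ be the preimage under $u_n$ of the ball of a
small radius $r$ about $q$, with $n$ large. Its area is at most $Ar^2$.

Suppose that the orders add up to $k\ge2$. There is $M\ge1$, independent of $r$,
such that $|\phi_n|>e^2M$ on the boundary circles of the branches with poles, and
$|\phi_n|<M$ on the others. The winding numbers of $\phi_n$ on the former add up
to $-k$. Put $h=\log|\phi_n/eM|$. For a regular value $s\in(-1,1)$, Stokes' theorem
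on $\{h>s\}$ gives $\int_{h=s}d\arg\phi_n\le2\pi(1-k)<0$. So these levels are
non-empty, and by \eqref{e:flux} Lemma~\ref{l:level} applies to $\{|h|<1\}$. It
bounds $\area G_n$ from below independently of $r$, a contradiction.

For ii), suppose that $\phi(p_1)\ne\phi(p_2)$. Choose $\eps>0$ so that every value
of $\phi$ over $q$ other than $\phi(p_1)$ is at distance more than $3\eps$ from
$\phi(p_1)$. Put $h=\log(|\phi_n-\phi(p_1)|/\eps)$. The levels with $|s|<1$ miss
$\partial G_n$, and they are non-empty because the branches are joined. By Stokes'
theorem on $\{h>s\}$, the total winding of $\phi_n-\phi(p_1)$ along a regular level
is zero. We obtain the same contradiction.
\end{proof}

\subsection{Charts and limits of conormal vectors}
Given a curve, choose disjoint small discs $\Delta_i$ transversal to it at smooth
points, more than $d^2+2$ on each component. Choose also a smooth real $2$-form
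$\alpha$ on $X$. For nearby $C$ put $\psi(C)=\int_C\alpha$, $x_i=C\cap\Delta_i$,
and
\[
e(C)=(t,\psi(C),x_1,x_2,\dots)\in E=\rr\times\rr\times\cc\times\dots\times\cc .
\]
Distinct irreducible curves of degree at most $d$ have at most $d^2$ common points.
So $e$ is injective near the given curve, and it identifies a neighborhood in $\cZ$
with a closed subset of an open set in $E$. We call this a {\sl chart}. Every
component of every curve in the chart carries more than $d^2+2$ of the $x_i$. The
differential of $e$ is
\[
e_*(\tau,\xi)=\Bigl(\tau,\ \int_\Sigma u^*\iota_\xi d\alpha,\
\xi(x_1),\xi(x_2),\dots\Bigr).
\]
This also makes sense for $\tau=0$ and $\xi\in V(R+p_1+p_2)$, where $p_1\ne p_2$
are special points, and we then write $e_*\xi$. By Lemma~\ref{l:RR} iii), $e_*$ is
injective on this space and on $V(R)$. In particular the strata are embedded
submanifolds of $E$.

\begin{defi}
For a submanifold $H\subset E$ and $Z\in E$, let $\Lambda_Z(H)\subset E^*$ be the
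set of limits of covectors conormal to $H$ at points tending to $Z$. Let
$\Lambda_Z$ be the union of the sets $\Lambda_Z(\cS)$ over all strata $\cS$. A
smooth function $f$ is {\sl regular} at $Z$ if $df(Z)\notin\Lambda_Z$.
\end{defi}

We write covectors as $\ell=a\,dt+b\,d\psi+\sum\lambda_i$, where $\lambda_i$ is a
covector on $\Delta_i$. A section $\eta$ of $u^*K_X$ and a normal vector $\xi$ give
a $(1,0)$-form $\eta\xi=u^*\iota_\xi\eta$. This identifies $N^*\otimes K_\Sigma$
with $u^*K_X(R)$.

\begin{lem}\label{l:eta}
Let $\ell$ be conormal to a stratum at $C$. Then there is a section $\eta$ of
$u^*K_X$ such that
\begin{gather}
\ell(e_*(\tau,\xi))=\re\int_\Sigma\eta\wedge(D\xi-\tau\gamma)
\quad\text{for all $\tau$ and all smooth $\xi$},\label{e:rep}\\
|\nabla^{0,1}\eta|\le A(|\eta|+|b|).\label{e:ineq}
\end{gather}
It is smooth except on $R$ and at the $x_i$ with $\lambda_i\ne0$, where it is
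$O(|\zeta|^{-1})$. The constant $A$ depends only on $\alpha$ and the family $J_t$.
\end{lem}

\begin{proof}
The map $(\tau,\xi)\mapsto D\xi-\tau\gamma$ from $\rr\times W^{1,p}$ to $L^p$,
$p>2$, is surjective, and $\ell\circ e_*$ vanishes on its kernel. Duality gives a
section $\eta$ of $N^*\otimes K_\Sigma$ satisfying \eqref{e:rep}. It solves the
adjoint Cauchy--Riemann equation, whose right-hand side is a smooth term plus point
masses $\lambda_i$ at the $x_i$. The stated regularity follows.

Near a non-special point other than the $x_i$, extend $\eta$ to a $(2,0)$-form
$\phi\,\Omega$ on $X$, where $\Omega$ is one of finitely many fixed local frames of
$K_X$. For any map $u'$ we have
$\eta(\partial_xu',\partial_yu')=\eta(\partial_xu',\partial_yu'-J_t\partial_xu')$.
So the variation of $u^*\eta$ in the direction $\xi$ is $-\eta\wedge D\xi$. By
Cartan's formula it also equals $d(\eta\xi)+u^*\iota_\xi d\eta$. Hence
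\eqref{e:rep} implies $u^*\iota_\xi(\re d\eta+b\,d\alpha)=0$ for all $\xi$. Since
$u^*\Omega=0$, this reads
\[
\re(\dbar\phi\wedge\Omega\xi)=u^*\iota_\xi\bigl(\re(\phi\,d\Omega)+b\,d\alpha\bigr).
\]
The right-hand side involves only $\phi$, $b$ and fixed forms on $X$, which gives
\eqref{e:ineq}.
\end{proof}

\begin{prop}\label{p:limit}
Let $C_n\to Z$ in a chart, with all $C_n$ in one stratum, and let covectors
$\ell_n$ conormal to it at $C_n$ converge to $\ell$. After passing to a
subsequence, the sections $\eta_n$ converge away from the special points and the
$x_i$ to a section $\eta$ on $Z$, and the following holds.

{\rm i)} If the $C_n$ are immersed, $\eta$ is continuous at the special points.
Otherwise this holds except for at most one simple pole, which lies over the limit
$q$ of the cusps.

{\rm ii)} If the branches at $p_1,p_2$ are joined in every $C_n$ and do not lie
over $q$, then $\eta(p_1)=\eta(p_2)$.

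{\rm iii)} Let $(\tau,\xi)$ be a smooth solution of \eqref{e:lin} on $Z$, or let
$\tau=0$ and $\xi$ lie in $V(R)$ or $V(R+p_1+p_2)$. If at the special points
$\eta\xi$ is bounded, apart from simple poles with total residue zero, then
$\ell(e_*(\tau,\xi))=0$.

{\rm iv)} Suppose that for $t$ in an open interval containing $t(Z)$, the structure
$J_t$ is independent of $t$ on a neighborhood $O$ of a line $L\not\subset Z$. If
$\lambda_i=0$ whenever $\Delta_i\not\subset L$, then $|a|\le A|b|$. Here $A$
depends only on $d$, $\alpha$, $L$, $O$ and the family $J_t$.
\end{prop}

\begin{proof}
The curves converge smoothly near $x_i$. On a disc of fixed size about $x_i$, the
adjoint equation with right-hand side the point mass $\lambda_{i,n}$ therefore has
a solution bounded by $A'|\lambda_{i,n}|/|\zeta|$, where $A'$ may depend on $Z$.
Cut these solutions off and subtract them from $\eta_n$. The result is smooth at
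the $x_i$ and satisfies the hypothesis of Proposition~\ref{p:global} with
$M=A|b_n|+A'\sum|\lambda_{i,n}|$. So it is bounded by a constant times
$1/\dist(u_n,q_n)$, where $q_n$ is the cusp, and by a constant if there is no cusp.
Elliptic estimates give the convergence, and Lemma~\ref{l:local} gives i) and ii).

By (C1), the integral of $1/\dist(\cdot,x)$ over the part of a cycle in any ball of
radius $r$ is at most $Ar$, for every $x$. Hence \eqref{e:rep} passes to the limit
for all $\tau$ and all $\xi$ vanishing near the special points. Apply it to
$\theta\xi$, where $\theta$ cuts off small discs about these points. As the discs
shrink, the right-hand side tends to the real part of a multiple of the total
residue of $\eta\xi$. This proves iii).

For iv), subtract only the local solutions with $\Delta_i\not\subset L$. Their
coefficients tend to zero. In the limit Proposition~\ref{p:global} gives
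$|\eta|\le A|b|/\dist(u,q)$ outside $O$, and $|\eta|\le A|b|$ there if the $C_n$
are immersed. Since $\gamma$ vanishes over $O$ and $a=-\re\int\eta\wedge\gamma$,
the claim follows.
\end{proof}

\section{Curves with prescribed singularities}\label{s:sing}

\subsection{Secants of an equisingular set}
Since $J_t$ is not generic, the curves with given singularities need not form a
manifold. We only need to control their secants. The {\sl paratingent cone} of a
set $S\subset E$ at $Z$ consists of the limits of $c_n(Z_n-Z_n')$, where
$c_n\in\rr$ and $Z_n,Z_n'\in S$ tend to $Z$.

\begin{lem}\label{l:secant}
Every non-empty set $S$ of curves in a chart has a non-empty relatively open subset
$S'$ such that the following holds at each $Z\in S'$.

{\rm i)} If $Z$ is elementary, then near $Z$ the set $S$ lies in the elementary
stratum of $Z$.

{\rm ii)} The paratingent cone of $S$ at $Z$ lies in a linear subspace
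$T_Z\subset E$ whose elements have the form $e_*(\tau,v^N)$. Here $v$ is a smooth
section of $u^*TX$, the pair $(\tau,v^N)$ solves \eqref{e:lin}, and
\begin{equation}\label{e:rel}
v(p)=v(p')\ \text{ if }u(p)=u(p'),\qquad v=v(p)+O(|\zeta|^{m_p}),
\end{equation}
for all special points $p,p'$, where $m_p$ is the multiplicity of the branch at $p$.
\end{lem}

\begin{proof}
{\sl Step 1. Choice of $S'$.} First pass to the open subset of $S$ where $\chi$ is
minimal. By (C3) the normalizations vary continuously there. Special points persist
under such variation, by positivity of intersections and \eqref{e:genus}. Their
number is bounded by the genus formula. Pass to the open subset where this number
is maximal, and then to the one where the number of singular points is maximal. Now
the special points move continuously, and their grouping by images is locally
constant. The multiplicities $m_p$ are upper semicontinuous, so they are constant on
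a smaller open set. This gives i).

At each singular point select one singular branch or, if there is none, two smooth
branches. Let $m$ be their multiplicity. Let $\beta$ be the largest integer such
that, for some germ $Y$ of a smooth real surface,
$\dist(u(\zeta),Y)=O(|\zeta|^\beta)$ on the selected branches. In coordinates
$(z,w)$ in which these branches are not vertical, this means that
\begin{equation}\label{e:contact}
w\circ u-\Phi(z\circ u)=O(|\zeta|^\beta)
\end{equation}
for a polynomial $\Phi$ in $z,\bar z$ of degree less than $\beta/m$. By (C2), two
distinct points of the selected branches with the same small $z$ are at distance at
least a fixed power of $|z|$. Hence $\beta$ is finite. The linear map sending
$\Phi$ to the $(\beta-1)$-jet of $\Phi(z\circ u)$ is injective. So, among branches
of multiplicity $m$, condition \eqref{e:contact} is closed, and $\Phi$ is given by
a smooth function of the jet of $u$. Thus $\beta$ is upper semicontinuous. Let $S'$
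be an open set on which all the numbers $\beta$ are constant.

\smallskip
{\sl Step 2. Linearization.} Let $Z_n\ne Z_n'$ in $S'$ tend to $Z\in S'$. Represent
them by maps $u_n,u_n'$ of the surface $\Sigma$ of $Z$, with the special points and
the $x_i$ as fixed marked points. Take the complex structures $j_n,j_n'$ in a
Teichm\"uller slice for the marked surface whose members agree near the marked
points. Let $\eps_n$ be the distance between $(t_n,j_n,u_n)$ and
$(t_n',j_n',u_n')$, using the $C^0$-distance for maps. By elliptic estimates, the
differences divided by $\eps_n$ subconverge in $C^\infty$ to a non-zero first order
deformation $(\tau,\dot\jmath,v)$. It satisfies \eqref{e:rel}, the conditions
$v(x_i)\in T\Delta_i$, and the linearization of \eqref{e:contact},
\begin{equation}\label{e:lincontact}
v^w-d\Phi(v^z)=\dot\Phi(z\circ u)+O(|\zeta|^\beta)
\quad\text{for some polynomial }\dot\Phi .
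\end{equation}
Let $T_Z$ be the image under $e_*$ of the space of all first order deformations
satisfying these linear conditions. It suffices to show that $e_*$ is injective on
this space. Indeed, then $(Z_n-Z_n')/\eps_n$ subconverges to a non-zero vector of
$T_Z$.

\smallskip
{\sl Step 3. Injectivity.} Suppose that $e_*(\tau,v^N)=0$. Then $\tau=0$, and
$v^N=0$ by Lemma~\ref{l:RR} iii). So $v=du(y)$ for a vector field $y$ on
$\Sigma\setminus R$ with $\dbar y=-\frac12j\dot\jmath$. It vanishes at the $x_i$
and is meromorphic near the special points. If $v$ vanishes at all special points,
then so does $y$, by \eqref{e:rel}. In that case $\dot\jmath$ is a trivial
deformation of the marked surface, so $\dot\jmath=0$ and $y=0$, as required.

Suppose then that $v\ne0$ over some singular point. Use coordinates as in (C2), with
$z\circ u=\zeta^m+O(|\zeta|^{m+1})$ on the selected branches. Then $a=v^z(p)\ne0$,
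and $y$ has leading term $\frac am\zeta^{1-m}\partial_\zeta$. Let $\partial_a$
denote the derivative along this leading term, which is the constant real vector
field $a$ in the variable $\zeta^m$. Let $Q(\zeta,\bar\zeta)$ be the homogeneous
term of degree $\beta$ on the left of \eqref{e:contact}. The left-hand side of
\eqref{e:lincontact} is the derivative along $y$ of that of \eqref{e:contact}.
Therefore
\[
\dot\Phi(z\circ u)=\partial_aQ+O(|\zeta|^{\beta-m+1}).
\]
For two smooth branches this gives $\partial_a(Q_1-Q_2)=0$. That is impossible,
because $Q_1-Q_2=c\zeta^\beta$ with $c\ne0$.

For a singular branch it shows that $\partial_aQ$ is a polynomial in
$\zeta^m,\bar\zeta^m$. Subtracting from $Q$ a homogeneous polynomial in
$\zeta^m,\bar\zeta^m$, we obtain $Q'$ with $\partial_aQ'=0$. Put
$x=\im(\bar a\zeta^m)$. On a sector where $x>0$, homogeneity gives
$Q'=cx^{\beta/m}$, so $(Q')^m=c^mx^\beta$ identically. As $x$ is a product of
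distinct linear factors, either $c=0$ or $m$ divides $\beta$. In both cases $Q$ is
a polynomial in $\zeta^m,\bar\zeta^m$, contrary to the maximality of $\beta$.
\end{proof}

\subsection{Comparison with the limits of conormals}
Let $Z\in S'$ be as in Lemma~\ref{l:secant}. If $Z$ is elementary, we take for
$T_Z$ the tangent space of its elementary stratum. Let $P\subset E^*$ be the
annihilator of $T_Z$.

\begin{prop}\label{p:codim}
Let $\cS$ be a stratum not containing $Z$. Then $\Lambda_Z(\cS)$ is covered by
finitely many linear subspaces $\Lambda$ with $\dim P/(P\cap\Lambda)\ge2$. For
$\cS=\cV$ they can be chosen so that, in addition,

{\rm i)} $\Lambda\subset P$, if $Z$ is elementary;

{\rm ii)} $\dim P/(P\cap\Lambda)\ge4$, if $Z$ is not elementary.
\end{prop}

\begin{proof}
Let $\ell\in\Lambda_Z(\cS)$, with $C_n$ and $\eta$ as in Proposition~\ref{p:limit}.
For unramified points $p_1\ne p_2$ with the same image, let $V_{12}$ consist of
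those $\xi\in V(p_1+p_2)$ for which $\Omega\xi$ has opposite residues at $p_1$ and
$p_2$. If $\deg R\le1$, it contains $V(0)$ with codimension two, by
Lemma~\ref{l:RR}. We shall choose a space $V$ from the finite list $V(R)$,
$V(R-p)$, $V_{12}$, with $p$ special, so that $\ell$ lies in the annihilator
$\Lambda$ of $e_*V$ by Proposition~\ref{p:limit} iii). Put
$W=\{\xi\in V(0):e_*\xi\in T_Z\}$. Since $e_*$ is injective on $V+V(0)$,
\[
\dim P/(P\cap\Lambda)=\dim V/(V\cap W).
\]

{\sl Case 1: $Z$ is elementary.} Here $W=V(0)$. If $Z$ has a cusp and the $C_n$
have none, take $V=V(R)$. Otherwise $Z$ and $C_n$ have the same number of cusps,
because by \eqref{e:genus} a cusp of $C_n$ can only tend to the cusp of $Z$. The
part of $C_n$ near that cusp is then a disc. As $Z\notin\cS$, the branches of some
node of $Z$ must be joined along a subsequence. Take $V=V_{12}$ for this node. In
both cases $\dim V/W=2$. If $\cS=\cV$, then $\eta$ is bounded at the special
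points. So $\ell$ vanishes on $T_Z$, and we may replace $\Lambda$ by
$\Lambda\cap P$.

\smallskip
{\sl Case 2: $Z$ is not elementary.} Let $p$ be the special point at which $\eta$
has a pole, or any special point if there is none. Take $V=V(R-p)$. It suffices to
find a divisor $F\le R-p$ and a point $p'$ such that
\[
V(F)\cap W\subset V(F-p')\qquad\text{and}\qquad\dim V(F)/V(F-p')=2 .
\]
If $R$ is neither $0$ nor $p$, take $F=R-p$ and a point $p'$ at which $F$ is
positive. The inclusion holds because the elements of $W$ are bounded.

Otherwise $Z$ has a singular point which is neither a node nor an ordinary cusp. At
a branch \eqref{e:cusp}, relation \eqref{e:rel} gives
\[
v^N=v^w(0)-\tfrac32c_3\,v^z(0)\,\zeta+O(|\zeta|^2).
\]
At least one of the following occurs, and in each case this formula and
\eqref{e:rel} give the inclusion.
\begin{itemize}
\item $R=p$ and $c_3=0$. Take $F=-p$ and $p'=p$.
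\item $R=p$, $c_3\ne0$, and another point $p'$ has the same image as $p$. Take
$F=-2p$.
\item There are two tangent smooth branches at points $p_1,p'$, or three pairwise
transversal smooth branches at points $p_1,p_2,p'$ with a common image. Label them
so that $p'\ne p$. Let $F$ be the minimum of $R-p$ and $-p_1$, respectively of
$R-p$ and $-p_1-p_2$.
\end{itemize}
In all cases $R-F+p'$ is effective of degree at most $4$. If $p'$ lies on a
component of degree at most two, its degree on that component is at most $2$. So
Lemma~\ref{l:RR} ii) gives the required dimension.

It remains to prove ii). Now the $C_n$ are immersed and $\eta$ has no pole at the
special points. If $R\ne0$, take $V=V(R)$ and $p\in R$. Then
$W\subset V(R-p)\subset V(R)$, and each inclusion has codimension at least two. If
$R=0$, then $\chi(Z)\ne\chi_0$, so by (C3) two branches are joined along a
subsequence. Take $V=V_{12}$. Again each inclusion in
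$W\subset V(0)\subset V_{12}$ has codimension at least two.
\end{proof}

\section{Morse theory at singular curves}\label{s:morse}

\subsection{Absence of local minima}
We work in a fixed chart, with a Euclidean norm on $E$. Call a tuple of covectors
{\sl free for $H$ at $Z$} if no non-trivial linear combination of them lies in
$\Lambda_Z(H)$. The sets $\Lambda_Z(H)$ form a closed conic subset of
$E\times E^*$, so this condition is open in the point and the tuple. Suppose that
$\Lambda_Z(H)$ is covered by subspaces $\Lambda$, and that a free tuple has span
$W$. It remains free when we add a covector lying in none of the spaces
$\Lambda+W$.

\begin{lem}\label{l:rho}
Let $S\subset E$ be closed near $Z\in S$, let $\lambda\in E^*$ vanish on the
paratingent cone of $S$ at $Z$, and let $\eps>0$. Then near $Z$ there is a
continuous function $\rho$ which vanishes on $S$, is smooth off $S$, and satisfies
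$|d\rho-\lambda|<\eps$ there.
\end{lem}

\begin{proof}
Near $Z$ the restriction $\lambda|_S$ is $\eps/2$-Lipschitz. Extend it with the same
Lipschitz constant, smooth the extension off $S$, and subtract it from $\lambda$.
\end{proof}

\begin{prop}\label{p:min}
Let $U$ be an open set of the chart. Let $H$ be an open and closed subset of
$\cV\cap U$, or of $\cV\cap U\cap\{\rho_0=0\}$, where $\rho_0$ is smooth and
regular on $U$. If a smooth function $f$, restricted to $\overline H$, has a local
minimum at $Z\in\overline H\cap U$, then $df(Z)\in\Lambda_Z(H)$. Moreover,
$\Lambda_Z(H)$ is contained in $\Lambda_Z(\cV)$ in the first case, and in
$\Lambda_Z(\cV)+\rr\,d\rho_0$ in the second.
\end{prop}

\begin{proof}
The last assertion is clear in the first case. In the second, a conormal of $H$ is
a conormal of $\cV$ plus a multiple of $d\rho_0$. Along a convergent sequence the
multiples stay bounded, because $\rho_0$ is regular.

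Suppose that the main assertion fails. Let $S$ be the closure in $U$ of the set of
points at which it fails for some $f$. It holds on $H$, which is open in
$\overline H$, so $S\cap\cV=\emptyset$. The open subset $S'$ of
Lemma~\ref{l:secant} contains a point $Z$ at which it fails, say for $f$. We may
assume that $Z=0$ and $f(Z)=0$.

By Proposition~\ref{p:codim}, the set $\Lambda_Z(H)$ is covered by finitely many
subspaces meeting $P$ in codimension at least two. In the second case we use the
subspaces $\Lambda+\rr\,d\rho_0$. If $Z$ is not elementary, their codimension is at
least three by ii). If $Z$ is elementary, then $d\rho_0\notin P$ by regularity, so
$P\cap(\Lambda+\rr\,d\rho_0)=\Lambda$ by i).

Hence there is $\lambda\in P$ such that $(df,\lambda)$ is free for $H$ at $Z$. Take
$\rho$ from Lemma~\ref{l:rho} with small $\eps$. On a small closed ball $B_r$ about
$Z$ we then have $f\ge0$ on $\overline H$, and the pair $(d(f+|x|^2),d\rho)$ is
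free for $H$ off $S$. In particular $\rho$ is a submersion on $H$. So $H\cap B_r$
contains a point with $f+|x|^2<r^2$ and $\rho\ne0$. For small $\eps'>0$, the
function
\begin{equation}\label{e:barrier}
f+|x|^2+\eps'\rho^{-2}
\end{equation}
therefore attains its minimum over $\overline H\cap B_r$ at an interior point of
$B_r$ outside $S$. Its differential there is not a limit of conormals of $H$. This
contradicts the definition of~$S$.
\end{proof}

\subsection{Extension across a level}
Fix a covering space of $\cV$. By a {\sl section over} an open set $U$ of $\cZ$ or
of $E$ we mean a continuous section of this covering over $U\cap\cV$. For
Theorems~\ref{main1} and~\ref{main2} only trivial coverings are needed, and a
section is then a locally constant function.

\begin{defi}
A continuous function $f$ has the {\sl extension property} at $Z$ if, for every
neighborhood $U$ of $Z$, the following holds. Each section over
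$U\cap\{f<f(Z)\}$ agrees near $Z$ with a section over a neighborhood of $Z$, and
any two such extensions agree near $Z$.
\end{defi}

The next lemma is a version for sheaves of sets of Kashiwara's deformation lemma
\cite[Proposition~2.7.2]{KS}.

\begin{lem}\label{l:sweep}
Let $f$ and $\theta\ge0$ be continuous on an open subset of $\cZ$, and let $\theta$
have compact support $K$. Assume that for every $c\in[0,1]$ the function
$f-c\theta$ has the extension property at all its zeros in $K$. Then every section
over $\{f<0\}$ extends uniquely to $\{f<\theta\}$.
\end{lem}

\begin{proof}
Put $U_c=\{f<c\theta\}$ and $K_c=K\cap\{f=c\theta\}$. For $c>0$, the set $U_c$ is
the union of the $U_{c'}$ with $c'<c$. If $O$ is a neighborhood of $K_c$, then
$U_{c'}\subset U_c\cup O$ for $c'$ close to $c$, by compactness. So for both
uniqueness and existence it suffices to pass from $U_c$ to a neighborhood of $K_c$.

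Let two sections over $U_b$ agree on $U_c$, where $c<b\le1$. A point of $K_c$ lies
in $U_b$ or in $K_b$. In either case both sections extend across it. The extensions
agree near this point, by the extension property of $f-c\theta$.

Given a section over $U_c$, cover $K_c$ by finitely many open sets $O_i$ carrying
local extensions, and shrink them to a cover by sets $O_i'\Subset O_i$. The points
of $\overline{O_i'}\cap\overline{O_j'}$ at which the germs of the two extensions
differ form a compact set. This set misses $K_c$. After removing these sets, the
extensions patch together.
\end{proof}

\begin{thm}\label{t:ext}
A smooth function on a chart has the extension property at every point where it is
regular.
\end{thm}

\begin{proof}
Two extensions differ on an open and closed subset $H$ of $\cV\cap U$, and
$f\ge f(Z)$ on $H$. By Proposition~\ref{p:min}, $Z\notin\overline H$. This proves
uniqueness.

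Let $S$ be the closure of the set of points at which existence fails for some
regular function. Existence is clear outside $\overline\cV$. It is also clear on
$\cV$, where $\{f<f(Z)\}$ is locally a half-space. Hence
$S\subset\overline\cV\setminus\cV$. Suppose that $S\ne\emptyset$. Choose $Z\in S'$,
a function $f$ regular at $Z$, and a section $\sigma$ which does not extend. We may
assume that $Z=0$ and $f(Z)=0$. If $Z$ is elementary, enlarge $S$ near $Z$ to the
elementary stratum of $Z$.

\smallskip
{\sl Step 1. Two functions vanishing on $S$.} By Proposition~\ref{p:codim} there is
$\lambda_1\in P$ such that $(df,\lambda_1)$ is free at $Z$ for all strata not
containing $Z$. There is also $\lambda_2\in P$ such that
$(df,\lambda_1,\lambda_2)$ is free for $\cV$. To see this we must check that
$P\not\subset\Lambda+\rr\,df+\rr\lambda_1$ for each of the subspaces $\Lambda$
covering $\Lambda_Z(\cV)$. If $Z$ is not elementary, this follows from
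Proposition~\ref{p:codim} ii). If $Z$ is elementary, then $df\notin P$ and
$\Lambda\subset P$. So the intersection with $P$ is the proper subspace
$\Lambda+\rr\lambda_1$.

Lemma~\ref{l:rho} now gives functions $\rho_1,\rho_2$ vanishing on $S$, a ball $B$
about $Z$, and $\eps>0$ with the following property. At every point of
$B\setminus S$, and for every covector $\ell$ with $|\ell-df|<\eps$,
\begin{equation}\label{e:free}
(\ell,d\rho_1)\text{ is free for all strata, and }
(\ell,d\rho_1,d\rho_2)\text{ is free for }\cV .
\end{equation}
The stratum containing $Z$, if there is one, imposes no condition, since its closure
misses $B\setminus S$. We take $B$ so small that $\sigma$ is defined over
$B\cap\{f<0\}$.

\smallskip
{\sl Step 2. Extension off a hypersurface.} Let $\theta\ge0$ be smooth with compact
support in $B$, with $\theta(Z)>0$ and $|d\theta|<\eps$. Let $\kappa$ be a smooth
non-decreasing function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put
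$\theta_k=\theta\cdot\kappa(k\rho_1^2)$. The support of $\theta_k$ misses $S$, and
by \eqref{e:free} the functions $f-c\theta_k$, $c\in[0,1]$, are regular on it. By
the definition of $S$ they have the extension property there. Lemma~\ref{l:sweep}
extends $\sigma$ uniquely to each of the increasing sets $\{f<\theta_k\}$. Thus
$\sigma$ extends to $U\cap\{\rho_1\ne0\}$, where $U=B\cap\{f<\theta\}$ is a
neighborhood of $Z$.

\smallskip
{\sl Step 3. Extension across the hypersurface.} The set
$\cV\cap U\cap\{\rho_1=0\}$ is a smooth hypersurface in $\cV$. Let $H$ consist of
its points at which the limits of $\sigma$ from the two sides differ. Then $H$ is
open and closed in the hypersurface, and $f\ge0$ on $H$. Since $\sigma$ does not
extend, $Z\in\overline H$.

By \eqref{e:free}, $\rho_2$ is a submersion on $H$. So we can minimize
\eqref{e:barrier}, with $\rho=\rho_2$, over the part of $\overline H$ in a small
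closed ball. As before, the minimum is attained at an interior point $Z'\notin S$.
Apply Proposition~\ref{p:min} on $U\setminus S$ with $\rho_0=\rho_1$. It shows that
the differential of \eqref{e:barrier} at $Z'$ lies in
$\Lambda_{Z'}(\cV)+\rr\,d\rho_1$. This contradicts \eqref{e:free}.
\end{proof}

\subsection{Multiple components}
We say that the family $J_t$ {\sl fixes lines} if for every $t_0$ there is an open
set $O\subset X$, containing a $J_{t_0}$-line, on which $J_t=J_{t_0}$ for all $t$
near $t_0$.

\begin{thm}\label{t:mult}
If the family fixes lines, then $t$ and $-t$ have the extension property at every
point of $\cZ$.
\end{thm}

\begin{proof}
We treat $t$; the proof for $-t$ is the same. Let $Z$ be any $J_{t_0}$-cycle. Choose
a line $L\subset O$ which is not a component of $Z$. Take $\alpha=\varphi\,\omega$,
where $\varphi\ge0$ is smooth with zero set $\supp Z$, and put $r=(t-t_0)^2+\psi$.
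The function $r\ge0$ has only finitely many zeros in $\cZ$. Let $U$ be a small
relatively compact neighborhood of $Z$ whose closure contains no other zero and no
cycle containing $L$. Choose $r_0>0$ so that $U\cap\{r\le r_0\}$ is compact.

A cycle in $U$ meets $L$ in points $x_1,\dots,x_d$, counted with multiplicity, which
vary continuously. Identify $L$ with the unit sphere in $\rr^3$ and put
\[
\Theta=\sum_{i<j}|x_i-x_j|^{-2}\in[0,\infty].
\]
If $\Theta$ is finite, the cycle is reduced and meets $L$ transversally at smooth
points. Near such a curve we use a chart with the form $\alpha$ in which $d$ of the
discs lie in $L$. Then $r$ and $\Theta$ are smooth functions of the coordinates. By
Proposition~\ref{p:limit} iv) there is $\eps_0>0$, the same for all these curves,
with the following property:
\begin{equation}\label{e:reg}
\begin{gathered}
\text{a smooth function $f(t,\psi,x_1,\dots,x_d)$ is regular}\\
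\text{wherever $|\partial_tf-1|+|\partial_\psi f|<\eps_0$.}
\end{gathered}
\end{equation}
By Lemma~\ref{l:strata} ii), the set $\{\Theta=\infty\}$ has codimension at least
two in $\cV\cap U$.

For existence, let $\sigma$ be a section over $U\cap\{t<t_0\}$. With $\kappa$ as
above, put
\[
\theta=\eps\bigl(1-\kappa(2r/r_0)\bigr),\qquad
\theta_k=\theta\cdot\bigl(1-\kappa(\Theta/k)\bigr).
\]
The support of $\theta_k$ is compact and lies in $\{\Theta<\infty\}$. If $\eps$ is
small, independently of $k$, the functions $t-t_0-c\theta_k$ are regular on it by
\eqref{e:reg}. Theorem~\ref{t:ext} and Lemma~\ref{l:sweep} extend $\sigma$ to the
part of the neighborhood $\{t-t_0<\theta\}$ of $Z$ where $\Theta<\infty$. It then
extends across the remaining set of codimension two.

For uniqueness, suppose that two extensions over $U$ differ on a set $H$ with
$Z\in\overline H$. Then $t\ge t_0$ on $H$. For small $\eps$ and much smaller
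$\eps'$, the function $t-t_0+\eps r+\eps'\Theta$ takes a value less than $\eps r_0$
on $H$. So it attains its minimum over $\overline H\cap U\cap\{r\le r_0\}$ at a
point with $r<r_0$ and $\Theta<\infty$. It is regular there by \eqref{e:reg}, which
contradicts Proposition~\ref{p:min}.
\end{proof}

\begin{corol}\label{c:lef}
If the family fixes lines, the inclusions $\cV_0\subset\cV$ and $\cV_1\subset\cV$
are bijective on $\pi_0$ and surjective on the fundamental group of every
component.
\end{corol}

\begin{proof}
Apply Lemma~\ref{l:sweep} to $f=t$ and a compactly supported function $\theta(t)$
with values in $[0,2]$ and equal to $2$ on $[0,2]$. The space $\cV$ is a product
over $t\le0$ and over $t\ge1$. Hence, for every covering of $\cV$, each section
over $\cV_0$ extends uniquely to $\cV$. The trivial double covering gives the
assertion about $\pi_0$. On a component, the connected covering which corresponds
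to the image of $\pi_1(\cV_0)$ has a section over $\cV_0$. So it has a global
section and is one-sheeted. For $\cV_1$ use $-t$.
\end{proof}

\section{The isotopy problem in $\cp^2$}

\subsection{Proofs of the main theorems}
It remains to construct suitable families.

\begin{lem}\label{l:path}
Any $J,J'\in\cJ$ are joined by a family which fixes lines. If $J'$ is close to $J$,
the family can be chosen close to $J$.
\end{lem}

\begin{proof}
Since $\cJ$ is connected, it suffices to treat $J'$ close to $J$ and then to
concatenate, pausing at each junction. Take three $J$-lines without a common point,
and neighborhoods $O_i$ of them whose closures have no common point. Choose a
partition of unity $\varphi_1+\varphi_2+\varphi_3=1$ with $\varphi_i=0$ on $O_i$.
Write $J'=J\exp Y$, where $Y$ is a small $J$-antilinear endomorphism. Switch on the
summands $\varphi_iY$ of $Y$ one after another, again with pauses. During the
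$i$-th step the structure is constant on $O_i$, and by (C4) this set still contains
a line.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
The manifold structure and the dimension follow from Lemma~\ref{l:strata} and the
Riemann--Roch formula. For the standard structure, the irreducible nodal curves of
degree $d$ and genus $g$, where $0\le g\le(d-1)(d-2)/2$, form a non-empty
irreducible variety \cite{Ha}. The nodal algebraic curves with prescribed degrees
and genera of components are parameterized by a non-empty Zariski open subset of a
product of such varieties. So they form a non-empty connected set.

Join $J$ to the standard structure by Lemma~\ref{l:path}. For every $\chi_0$,
Corollary~\ref{c:lef} gives a bijection $\pi_0(\cV_0)\cong\pi_0(\cV_1)$. It
preserves the degrees and genera of the components, since these are locally constant
on $\cV$. By Lemma~\ref{l:strata} ii), removing the curves which are not nodal does
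not change $\pi_0$ of either fiber.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Lemma~\ref{l:strata} holds for any smooth path. So the irreducible nodal
$J_t$-curves of the given degree and genus form a manifold on which $t$ is a
submersion. By Theorem~\ref{main1} all its fibers are non-empty and connected.
Choose local sections over finitely many intervals covering $[0,1]$, the first
through $C_0$ and the last through $C_1$. Join consecutive sections by a path in a
common fiber. A compact subset of a fiber has a product neighborhood, so these paths
can be tilted to give a smooth section over $[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main3}]
Near each of its points, $\cW$ is a product of a ball and an open subset of $\cJ$,
by the implicit function theorem. The fibers $\cW(J)$ are non-empty and connected.
Let $G(C,J)$ be the image of $\pi_1(\cW(J),C)$ in $\pi_1(\cW,(C,J))$. By
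Lemma~\ref{l:path} and Corollary~\ref{c:lef}, these subgroups at nearby points
correspond under transport along a short path. Hence they correspond under transport
along every path. So $G$ is normal, and the associated connected covering of $\cW$
is trivial over every fiber. This covering is therefore pulled back from $\cJ$,
which is contractible. Thus $G=\pi_1(\cW)$.

A symplectic isotopy between two embedded $J$-curves lifts to a path in $\cW$ with
both ends in $\cW(J)$. This gives the second assertion.
\end{proof}

\subsection{Isotopies with constraints}\label{p:appl}
A symplectic surface with only positive transversal double points is holomorphic for
some tame structure \cite[\S1.1]{Sh1}. So Theorem~\ref{main2} implies the symplectic
isotopy theorem, and we are still free to choose the path. We give two examples. The
first was proved for embedded surfaces and embedded $\Gamma$ in
\cite[Theorem~9.1]{LLS}; see also \cite[\S10]{LLS}, where a nodal component is added
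to a fixed arrangement.

\begin{corol}
Let $\Gamma\subset\cp^2$ be a reduced curve with arbitrary singularities,
holomorphic for some $J\in\cJ$. Consider irreducible symplectic surfaces with only
positive nodes, of given degree and genus, which meet $\Gamma$ transversally and
positively at smooth points of both. Any two of them are isotopic through such
surfaces.
\end{corol}

\begin{proof}
Let $C_0,C_1$ be the surfaces. Choose $J_i\in\cJ$ making $C_i\cup\Gamma$ holomorphic
and equal to $J$ near the singular points of $\Gamma$. The tame linear structures
preserving a given symplectic plane form a contractible set. So $J_0$ and $J_1$ are
joined by a path for which $\Gamma$ stays holomorphic. By Theorem~\ref{main1} and
Lemma~\ref{l:strata} ii), the $J_t$-curves of the required kind form a non-empty
connected set for each $t$. Now repeat the proof of Theorem~\ref{main2}.
\end{proof}

The {\sl K\"ahler angle} $\vartheta$ of an oriented tangent plane is defined by
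$\cos\vartheta=\omega(e_1,e_2)$, where $e_1,e_2$ is an oriented basis, orthonormal
for the Fubini--Study metric.

\begin{corol}
Let $C_0\subset\cp^2$ be a closed connected embedded surface with K\"ahler angle at
most $\vartheta_0<\pi/2$. Then there is an isotopy $C_t$, $t\in[0,1]$, such that
$C_t$ has K\"ahler angle at most $(1-t)\vartheta_0$. In particular $C_1$ is
algebraic.
\end{corol}

\begin{proof}
The orthogonal complex structures on a tangent space which induce the given
orientation form a round $2$-sphere. Every oriented plane is a complex line for
exactly one of them, and its K\"ahler angle is the distance from this structure to
the standard one. The structures at distance at most $\vartheta_0$ are tame and form
a bundle of discs over $\cp^2$. The tangent planes of $C_0$ give a section of this
bundle along $C_0$. Extend it to $\cp^2$, contract it radially, and apply
Theorem~\ref{main2}.
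\end{proof}

\begin{remark}
Proposition~\ref{p:global} uses all of $c_1(\cp^2)=3$. One unit is spent on the line
$L$, one on the cusp, and one keeps the bundle negative. Some assumption of this
kind is necessary when $J$ is fixed: on a general del Pezzo surface of degree one,
the rational anticanonical curves are twelve isolated nodal curves. So
Theorem~\ref{main1} does not extend to all classes with $c_1>0$. We prove nothing
here about Conjecture~1 of \cite{Sh1}, in which $J$ may vary, for manifolds other
than $\cp^2$.
\end{remark}

\end{document}
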